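# Cubic NLS at a junction: global decay, modified scattering, and logarithmic damping of the threshold resonance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study small solutions of $iu_t=Hu+b(x)|u|^2u$ on a star graph. Here $H\ge 0$ is a Schrödinger operator, and $b$ may have a different limit on each edge. We prove $t^{-1/2}$ decay for all time and modified scattering, with no symmetry or genericity assumption. On the line this covers an interface between two nonlinear media. It also covers arbitrary non-generic potentials without bound states, for which decay was known only up to time $\exp(c/\varepsilon^2)$. When a zero-energy resonance sees different nonlinear strengths on different edges, it is damped at quintic order. The solution then decays locally like $t^{-1/2}(\log t)^{-1/4}$, with an explicit constant independent of the data.

## 1. The problem and the results

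### 1.1 Setting

Let $\Gamma$ consist of $N\ge1$ copies of $[0,\infty)$ joined at a vertex $o$, and let $x$ be the distance to $o$. Derivatives are taken edgewise. We write $\int$ for the integral over $\Gamma$, $\int_j$ for the integral over edge $j$, and $f(0_j)$ for the trace at $o$ from edge $j$. The space $H^1(\Gamma)$ consists of the edgewise $H^1$ functions that are continuous at $o$.

Let $H$ be the self-adjoint operator with quadratic form
$$Q(u)=\int\big(|u'|^2+V|u|^2\big)+\nu|u(o)|^2,\qquad u\in H^1(\Gamma),$$
where $V$ and $\nu$ are real. We consider
$$iu_t=Hu+b(x)|u|^2u,\qquad u(0)=u_0. \tag{1.1}$$
The coefficient $b$ is real and locally absolutely continuous on each closed edge. It may jump at $o$. The line is the case $N=2$, $\nu=0$. Throughout we assume
$$H\ge0,\qquad \int\big(\langle x\rangle^{1+\delta}|V|+\langle x\rangle^{\delta}|b'|\big)<\infty\quad\text{for some }\delta\in(0,\tfrac14]. \tag{1.2}$$
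Put $\|u_0\|_\Sigma=\|u_0\|_{H^1}+\|xu_0\|_2$.

By Lemma 3, there is a unique bounded continuous $\varphi$ with $\varphi''=V\varphi$ on each edge and $\varphi(o)=1$. It is positive. We call $H$ *resonant* if $\sum_j\varphi'(0_j)=\nu$, that is, if $H\varphi=0$. On the line this means that $V$ is non-generic.

Let $\beta=b\varphi^2$. Let $\varphi_j,b_j,\beta_j$ be the limits of $\varphi,b,\beta$ along edge $j$. Define
$$p_j=\frac{\varphi_j^2}{\sum_l\varphi_l^2},\quad \bar\beta=\sum_j p_j\beta_j,\quad \sigma_j=\beta_j-\bar\beta,\quad \sigma=\Big(\sum_j p_j\sigma_j^2\Big)^{1/2},\quad \gamma=3\sigma^2\log2 .$$

### 1.2 Previous results

On the line with $V=0$ and $b=\pm1$, small-data decay and modified scattering go back to Hayashi–Naumkin [HN]. Potentials were treated by Naumkin [N], Delort [Del], Germain–Pusateri–Rousset [GPR] and Chen–Pusateri [CP1]. The repulsive delta potential was treated by Masaki–Murphy–Segata [MMS]. The best results known to me are the following. The first three concern the line and operators without bound states.

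* **Stewart [St]** proved modified scattering when $\langle x\rangle^{2+}V\in L^1$, provided $V$ is generic or the solution stays orthogonal to the resonance.
* **Chen–Pusateri [CP2]** proved it for non-generic $V$ with $\langle x\rangle^{5/2+}V\in L^1$, provided the resonance has a parity.
* **Polneau [P]** treated non-generic $V$ without symmetry, with $\langle x\rangle^{5/2+}V\in L^1$. For data of size $\varepsilon$, the result is $t^{-1/2}$ decay for $|t|\le\exp(c/\varepsilon^2)$. Global decay and asymptotics are left open there. The obstruction is a $t^{1/4}$ growth in the bound for the weighted norm.
* **Chen–Murphy [CM]** allow a variable coefficient $b$ with the same limit at both ends.
* **Aoki–Inui–Miyazaki–Mizutani–Uriya [A]** proved modified scattering on star graphs with $V=0$, $\nu=0$ and constant $b$.

In each of the global results, the resonance is absent, or it is not excited, or $\sigma=0$.

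### 1.3 New results

**Theorem 1.** Assume (1.2), and put $\mu=\delta/8$. If $\|u_0\|_\Sigma$ is small enough, the solution of (1.1) satisfies
$$\|u(t)\|_\infty\le C\|u_0\|_\Sigma\langle t\rangle^{-1/2}\qquad(t\in\mathbb R).$$
There are $W_j\in C(0,\infty)\cap L^2(0,\infty)$, with $|W_j|\le C\|u_0\|_\Sigma$, such that the function given on edge $j$ by
$$u_{\rm as}(t,x)=t^{-1/2}e^{ix^2/4t}\,W_j(x/t)\,e^{-ib_j|W_j(x/t)|^2\log t}$$
satisfies $\|u(t)-u_{\rm as}(t)\|_2\to0$ as $t\to\infty$. Moreover, for $t\ge1$ and $x>0$,
$$|u-u_{\rm as}|\le C\|u_0\|_\Sigma\,t^{-1/2}\big(t^{-\mu}+(1+x^2/t)^{-\mu}\big). \tag{1.3}$$

The next theorem describes the region $x\lesssim\sqrt t$. Say that $u$ has *fast local decay* if $\sup_{x\le L\sqrt t}|u(t,x)|=O(t^{-1/2-\delta/20})$ for every $L$. For a constant $C_*$ depending only on the equation, consider the condition
$$\Big|\int u_0\varphi\Big|>C_*\|u_0\|_\Sigma^3. \tag{1.4}$$
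It holds for all small nonzero multiples of any datum that is not orthogonal to $\varphi$.

**Theorem 2.** Let $u$ be as in Theorem 1. All limits as $t\to\infty$ below are uniform on $x\le L\sqrt t$, for each $L$.

1. If $H$ is not resonant, $u$ has fast local decay.
2. If $H$ is resonant and $\sigma=0$, then $\sqrt t\,|u|/\varphi$ tends to a constant. This constant is positive under (1.4).
3. If $H$ is resonant and $\sigma>0$, then either $u$ has fast local decay, or all of the following hold:
$$|u(t,x)|\sim\frac{\varphi(x)}{\sqrt t\,(4\gamma\log t)^{1/4}}\qquad(t\to\infty), \tag{1.5}$$
$$|W_j(c)|\sim\frac{\varphi_j}{(8\gamma\log(1/c))^{1/4}}\qquad(c\to0), \tag{1.6}$$
$$\big\|\big(x+2it(\partial_x-\varphi'/\varphi)\big)u(t)\big\|_2\asymp t^{1/4}(\log t)^{-3/4}\qquad(t\to\infty). \tag{1.7}$$
Under (1.4), the second alternative holds.

**Example: an interface.** On $\mathbb R$, take $V=0$ and $b(\pm\infty)=b_\pm$ with $b_+\ne b_-$. Then (1.5) reads
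$$|u|\sim t^{-1/2}\big(3\log2\,(b_+-b_-)^2\log t\big)^{-1/4}.$$

**Example: an asymmetric resonance.** On $\mathbb R$, take $b=\pm1$ and $V$ non-generic. Formula (1.5) is unchanged when $\varphi$ is rescaled, so normalize $\varphi_+^2+\varphi_-^2=1$. The zero-energy transmission and reflection coefficients satisfy $\mathcal T=2\varphi_+\varphi_-$ and $|\mathcal R|=|\varphi_+^2-\varphi_-^2|$. If $\mathcal R\ne0$, then (1.5) reads
$$|u|\sim\varphi(x)\,t^{-1/2}\big(3\log2\;\mathcal T^2\mathcal R^2\log t\big)^{-1/4}.$$

Thus the decay in [P] holds for all time. By (1.7), the growth $t^{1/4}$ is really present in our weighted norm, up to a logarithm. Theorem 1 also lowers the decay assumption to $\langle x\rangle^{1+}V\in L^1$ in the cases known before.

### 1.4 Method

The key idea comes from [CP2]. A localized cubic source of size $t^{-1/2}$ is harmless if it vanishes at zero frequency, because an $L^\infty_xL^2_t$ smoothing estimate replaces the missing local decay.

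We use this idea to collapse every localized source to a point source at the vertex. One point source survives, with strengths $\sigma_j$. We solve for the wave it emits and compute its feedback on the zero mode. The feedback is dissipative, in analogy with the radiation damping of bound states found by Soffer–Weinstein [SW].

We also use the factorization $H=A^*A$ (see [Dei], and [LS] for its use in kink stability) and the wave packet testing of Ifrim–Tataru [IT]. Stewart [St] applied wave packet testing in the presence of a potential.

## 2. Factorization and smoothing

Inner products are linear in the first slot. We write $\chi_R$ for a smooth cutoff to $x\lesssim R$, obtained by dilation.

**Lemma 3.** The function $\varphi$ exists, and $\varphi\asymp1$. With $q=\varphi'/\varphi$,
$$|q|\lesssim\langle x\rangle^{-1-\delta},\qquad \langle x\rangle^{\delta}q,\ \ \langle x\rangle^{1+\delta}q',\ \ \langle x\rangle^\delta(xq)',\ \ \langle x\rangle^\delta\beta'\in L^1 .$$
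Put $D=\partial_x-q$ and $\kappa=\nu-\sum_jq(0_j)$. Then $\kappa\ge0$ and $Q(u)=\|Du\|_2^2+\kappa|u(o)|^2$.

*Proof.* On each edge, the bounded solutions of $f''=Vf$ are the multiples of the solution of the Volterra equation
$$f(x)=1+\int_x^\infty(z-x)V(z)f(z)\,dz.$$
Suppose $f(x_0)=0$ for some $x_0\ge0$. Then $u_R=f\chi_R1_{x\ge x_0}$, extended by zero to the other edges, lies in $H^1(\Gamma)$, and $Q(u_R)=O(1/R)$. Since $Q\ge0$, Cauchy–Schwarz gives $Q(u_R,g)\to0$ for every compactly supported $g\in H^1(\Gamma)$. But $Q(u_R,g)=-f'(x_0)\bar g(x_0)$ for large $R$, and $f'(x_0)\ne0$. This is a contradiction. Hence $f>0$, and we set $\varphi=f/f(0)$.

The bounds follow from $|q(x)|\lesssim\int_x^\infty|V|$ and $q'=V-q^2$. The formula for $Q$ follows by integration by parts. Finally $Q(\varphi\chi_R)\to\kappa$, so $\kappa\ge0$. ∎

Thus $H$ is resonant exactly when $\kappa=0$. Define the closed operator
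$$A:H^1(\Gamma)\subset L^2\to L^2\oplus\mathbb C,\qquad Au=(Du,\sqrt\kappa\,u(o)).$$
Then $H=A^*A$. The domain of $A^*$ consists of the pairs $\mathbf U=(U,U_o)$ with $U$ edgewise $H^1$ and $\sum_jU(0_j)=\sqrt\kappa\,U_o$. On this domain,
$$A^*\mathbf U=-U'-qU=-\varphi^{-1}(\varphi U)'.$$
Let $K=AA^*$. On each edge it acts as $-\partial_x^2+q^2-q'$. By the polar decomposition, $A^*$ intertwines the functional calculi of $K$ and $H$.

A *test solution* is $\mathbf U(t)=e^{-itK}\mathbf f$, where $\|\mathbf f\|=1$ and $\mathbf f$ has bounded spectral support. We always write $P=\varphi U$.

**Lemma 4 (smoothing).** For every test solution, every time interval $I$ of length at most $T$, and every point $x\ge0$ of edge $j$,
$$\|P(\cdot,x)\|_{L^2(I)}\lesssim T^{1/4},\qquad \|P(\cdot,x)-P(\cdot,0_j)\|_{L^2(I)}\lesssim x^{1/2}. \tag{2.1}$$

*Proof.* Let $B$ be $H$ or $K$. On each edge $B=-\partial_x^2+V_B$, with $\langle x\rangle V_B\in L^1$. For $K$, point values refer to the $L^2$ component.

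*Step 1: a spectral cluster bound.* We claim that for $k\ge0$ and $L\ge L_0$,
$$\|g\|_\infty\lesssim L^{-1/2}\|g\|\qquad\text{if } g=1_{[k,k+1/L]}(\sqrt B)g. \tag{2.2}$$
The vector $F=(B-k^2)g$ satisfies $\|F\|\le L^{-1}(2k+L^{-1})\|g\|$. Take an interval $J=[x_0,x_0+2L]$ in an edge, with right half $J'$. On $J$,
$$g(x)=g_0(x)+\int_x^{x_0+2L}\frac{\sin k(z-x)}{k}\,(V_Bg-F)(z)\,dz,\qquad g_0''+k^2g_0=0 .$$
The kernel is bounded by $\min(z,2L,1/k)$. So $F$ contributes $O(L^{-1/2}\|g\|)$, and Gronwall's inequality gives
$$\sup_J|g|\lesssim\sup_J|g_0|+L^{-1/2}\|g\|.$$
Next, $\sup_J|g_0|\lesssim L^{-1/2}\|g_0\|_{L^2(J')}$ uniformly in $k$. Indeed, after rescaling to $L=1$, this follows from compactness for bounded $k$, and from the almost orthogonality of $e^{\pm ikx}$ for large $k$. Using the integral equation again on $J'$, we get
$$\sup_J|g|\lesssim L^{-1/2}\|g\|+\Big(\int_L^\infty z|V_B|\,dz\Big)\sup_J|g| .$$
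For large $L_0$ this proves (2.2).

*Step 2: Plancherel in time.* Fix $x$, and fix $f$ of bounded spectral support. By (2.2), $m(\Omega)=(1_\Omega(\sqrt B)f)(x)$ is a complex measure, and $\sum_i|m(\Omega_i)|^2/|\Omega_i|\lesssim\|f\|^2$ for disjoint short intervals $\Omega_i$. By F. Riesz's criterion, $dm=h(k)\,dk$ with $\|h\|_2\lesssim\|f\|$. Hence
$$(e^{-itB}f)(x)=\int_0^\infty e^{-itk^2}h(k)\,dk .$$
As in [CP2], substitute $\lambda=k^2$ and use Plancherel in $t$. Applying the bound on $h$ to each dyadic spectral piece of $f$, we obtain
$$\|(e^{-itB}f)(x)\|_{L^2(\mathbb R)}^2=\pi\int_0^\infty\frac{|h|^2}{k}\,dk\lesssim\|B^{-1/4}f\|^2. \tag{2.3}$$

*Step 3: frequency splitting.* For the first bound in (2.1), split $\mathbf f$ at $\sqrt K=T^{-1/2}$. Use (2.3) on the high part. The low part is pointwise $O(T^{-1/4})$, by Cauchy–Schwarz in $k$.

For the second bound, split at $\sqrt K=1/x$. By (2.3), the high part is $O(x^{1/2})$ in $L^2_t$ at every point. The low part satisfies $P_{\rm low}'=-\varphi e^{-itH}A^*\mathbf f_{\rm low}$, and
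$$\|H^{-1/4}A^*\mathbf f_{\rm low}\|=\|K^{1/4}\mathbf f_{\rm low}\|\le x^{-1/2}.$$
Apply (2.3) and integrate over $[0,x]$. ∎

**Corollary 5 (collapse to the vertex).** Let $\langle x\rangle^\delta\psi\in L^1$. Suppose that on edge $j$, for $t\in[T,2T]$, we have $|f|\le m$ and $|f(t,x)-f(t,0_j)|\le m(x/\sqrt T)^{1/2}$. Then
$$\int_T^{2T}t^{-1/2}\Big|\int_j\psi f\bar P-(f\bar P)(t,0_j)\int_j\psi\Big|\,dt\lesssim_\psi m\,T^{1/4-\delta/2}.$$

*Proof.* By (2.1), the $L^2_t[T,2T]$ norm of $(f\bar P)(x)-(f\bar P)(0_j)$ is
$$\lesssim mT^{1/4}\min\big(1,(x/\sqrt T)^{1/2}\big)\le mT^{1/4-\delta/2}x^\delta .$$
Apply Cauchy–Schwarz in $t$ and integrate against $|\psi|$. ∎

**The Cauchy problem.** Small data give a unique solution $u\in C(\mathbb R;H^1(\Gamma))$, with $xu\in C(\mathbb R;L^2)$ and
$$\|u(t)\|_{H^1}+\langle t\rangle^{-1}\|xu(t)\|_2\lesssim\|u_0\|_\Sigma. \tag{2.4}$$
This is the standard energy method [C, Ch. 3], which we recall. Project the equation and the data by $1_{[0,n]}(H)$. Mass, energy and the Gagliardo–Nirenberg inequality bound the approximate solutions in $H^1\subset L^\infty$. An $L^2$ difference estimate gives convergence and uniqueness. Lower semicontinuity and time reversal give energy conservation, and hence continuity in $H^1$. The statements about $xu$ follow from $|\frac d{dt}\|\vartheta u\|_2|\le2\|u'\|_2$ with $\vartheta=\min(x,R)$.

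## 3. The weighted quantity and its leading part

Put $n(z)=|z|^2z$ and $E=e^{ix^2/4t}$. For $t>0$ write
$$u=t^{-1/2}\varphi E\,v,\qquad w(t,y)=v(t,\sqrt t\,y),\qquad a(t)=v(t,o).$$
Let $w_j$ be the restriction of $w$ to edge $j$. Define
$$Z=tAu-\tfrac i2(xu,0)=\big(t^{1/2}\varphi Ev_x,\ \sqrt{\kappa t}\,a\big),\qquad \rho(t)=t^{-1/4}\|Z(t)\|.$$
Then
$$\|w_y\|_{L^2_y}\lesssim\rho,\qquad |w-a|\lesssim\rho\sqrt y,\qquad \sqrt\kappa\,|a|\le t^{-1/4}\rho. \tag{3.1}$$

Let
$$G(y)=\int_y^\infty e^{iz^2/4}dz,\qquad \Psi(y)=-e^{-iy^2/4}G(y).$$
We have $G(0)=\sqrt\pi e^{i\pi/4}$ and $|G|\lesssim\langle y\rangle^{-1}$. The function $G(x/\sqrt t)$ solves $iG_t=-G_{xx}$, and its $x$-derivative is $-t^{-1/2}E$.

In the resonant case, define the emitted wave $S$ and the zero mode $\alpha$ by
$$S=-\varphi^{-1}\varphi_j^2\sigma_j\,G(x/\sqrt t)\ \text{ on edge }j,\qquad \alpha(t)=\frac{\int u(t)\varphi}{G(0)\sum_l\varphi_l^2}.$$
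We identify $S$ with $(S,0)$. Note that $\|S\|\asymp\sigma t^{1/4}$.

**In the non-resonant case we set $\alpha$, $S$, $\sigma_j$, $\sigma$ and $\gamma$ equal to zero.** In both cases, put $R=Z-n(\alpha)S$.

**Lemma 6.** For every test solution,
$$i\frac d{dt}\langle Z,\mathbf U\rangle=t^{-1/2}\Big\{\int E\big[(\beta n(v))'-i(xq)'v\big]\bar P+\sum_j\big(\beta(0_j)n(a)+\tfrac i2a\big)\bar P(0_j)\Big\}, \tag{3.2}$$
$$i\frac d{dt}\langle S,\mathbf U\rangle=t^{-1/2}\sum_j\varphi_j^2\sigma_j\Big\{\bar P(0_j)+\int_j(\varphi^{-2})'E\bar P\Big\}. \tag{3.3}$$

*Proof.* Let $F=b|u|^2u=t^{-3/2}\varphi E\beta n(v)$. Since $A^*\mathbf U$ solves the linear equation for $H$,
$$i\tfrac d{dt}\langle Au,\mathbf U\rangle=\langle F,A^*\mathbf U\rangle.$$

Let $\vartheta$ be $x$ times a cutoff. It vanishes at $o$, so $\vartheta U\in H^1(\Gamma)$ and $(\vartheta u,0)\in D(A^*)$. Therefore
$$\begin{aligned}i\tfrac d{dt}\langle\vartheta u,U\rangle-\langle\vartheta F,U\rangle&=\langle Du,D(\vartheta U)\rangle-\langle A^*(\vartheta u,0),A^*\mathbf U\rangle\\&=\int\big[\vartheta'(u'\bar U-u\bar U')-2q\vartheta'u\bar U-2q\vartheta(u\bar U)'\big].\end{aligned}$$
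Remove the cutoff, integrate by parts, and use $\sum_jU(0_j)=\sqrt\kappa U_o$. This gives
$$i\tfrac d{dt}\langle xu,U\rangle=\langle xF,U\rangle+2\langle Au,\mathbf U\rangle-u(o)\sum_j\bar U(0_j)+2\int(xq)'u\bar U .$$
Consequently
$$i\tfrac d{dt}\langle Z,\mathbf U\rangle=t\langle F,A^*\mathbf U\rangle-\tfrac i2\langle xF,U\rangle-i\int(xq)'u\bar U+\tfrac i2u(o)\sum_j\bar U(0_j).$$
Now integrate by parts in $t\langle F,A^*\mathbf U\rangle=-t^{-1/2}\int E\beta n(v)\bar P'$. The term containing $E'$ cancels $-\frac i2\langle xF,U\rangle$. This proves (3.2).

For (3.3), note that $i\partial_t\bar P=\varphi^2(\varphi^{-2}\bar P')'$. With $G=G(x/\sqrt t)$,
$$\begin{aligned}i\frac d{dt}\int_j\varphi^{-2}G\bar P&=\int_j\big[-\varphi^{-2}G_{xx}\bar P+G(\varphi^{-2}\bar P')'\big]\\&=-G(0)\bar P'(0_j)-t^{-1/2}\bar P(0_j)-t^{-1/2}\int_j(\varphi^{-2})'E\bar P .\end{aligned}$$
To justify this, insert a cutoff at distance $L$. The extra terms are $O(L^{-1/2})$, because $G,G_x$ are bounded and $P,P'\in L^2$.

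Multiply by $-\varphi_j^2\sigma_j$ and sum over $j$. The first term drops out, because $P'(0_j)=-(A^*\mathbf U)(o)$ does not depend on $j$ and $\sum_j\varphi_j^2\sigma_j=0$. ∎

Define a bounded functional on $L^2(0,\infty)$ by
$$\ell(g)=G(0)^{-1}\int_0^\infty G(y)g(y)\,dy.$$

**Lemma 7.** $\ \ell(2\Psi+\bar\Psi)=-\frac\pi2-3i\log2$.

*Proof.* We have $\ell(\Psi)=-G(0)^{-1}\int_0^\infty e^{iy^2/4}\Psi^2\,dy$. Put $\varpi=e^{i\pi/4}$. The representation
$$-\Psi(y)=\varpi\int_0^\infty e^{-z^2/4+i\varpi yz/2}\,dz$$
shows that $|\Psi|\lesssim\langle y\rangle^{-1}$ in the sector $0\le\arg y\le\pi/4$. Also $|e^{iy^2/4}|\le1$ there. So we may rotate the contour to $y=2\varpi z$ with $z>0$. On this ray $G=2\varpi z\int_1^\infty e^{-z^2\lambda^2}d\lambda$. Hence
$$\begin{aligned}\ell(\Psi)&=-\frac{8i}{\sqrt\pi}\int_1^\infty\!\!\int_1^\infty\!\!\int_0^\infty z^2e^{-z^2(\lambda_1^2+\lambda_2^2-1)}dz\,d\lambda_1d\lambda_2\\&=-2i\int_1^\infty\!\!\int_1^\infty\frac{d\lambda_1d\lambda_2}{(\lambda_1^2+\lambda_2^2-1)^{3/2}}=-2i\int_1^\infty\frac{d\lambda}{\lambda(\lambda+1)}=-2i\log2 .\end{aligned}$$
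Next, $G\bar\Psi=(G^2/2)'\,\bar G$. Integration by parts gives
$$\ell(\bar\Psi)=-\tfrac12|G(0)|^2-\tfrac12\ell(\Psi)=-\tfrac\pi2+i\log2. \qquad∎$$

## 4. The equation for the zero mode

**The bootstrap.** Let $\theta=\delta/4$. Let $M$ be a large constant, to be fixed in Section 6, and put $T_0=M^{1/\theta}$. Assume $u_0\neq0$. By (2.4), there is $\varepsilon=C(M)\|u_0\|_\Sigma$ such that
$$\|v\|_\infty+\rho+|\alpha|+t^{-1/4}\|R\|\le\varepsilon\qquad\text{at }t=T_0.$$
Put $\eta=M\varepsilon$, so that $\eta T_0^{-\theta}=\varepsilon$. We assume that
$$\|v(t)\|_\infty+\rho(t)\le\eta\qquad\text{on }[T_0,T_*). \tag{4.1}$$
Until $M$ is fixed, implicit constants depend only on the equation and $\delta$. They do not depend on $M$ or $T_*$. We take $\eta$ as small as needed. Write $\tau=\log t$ and
$$r(t)=t^{-1/4}\|R(t)\|+\eta t^{-\theta}.$$

**Lemma 8.** On $[T_0,T_*)$ we have $|\alpha|+r\lesssim\eta$, and
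$$\|\partial_yw_j-\sigma_jn(\alpha)\Psi\|_2+|a-\alpha|\lesssim r,\qquad \rho\lesssim\sigma|\alpha|^3+r, \tag{4.2}$$
$$\|\partial_yn(w)\|_2\lesssim\sigma|\alpha|^5+\eta^2r. \tag{4.3}$$
Moreover,
$$i\partial_\tau\alpha=\bar\beta|\alpha|^2\alpha-\sigma^2\big(\tfrac\pi2+3i\log2\big)|\alpha|^4\alpha+O(\mathfrak e), \tag{4.4}$$
where
$$\mathfrak e=\eta\sigma|\alpha|^6+(|\alpha|^2+\eta r)\,r+\eta^3t^{-\theta}\lesssim\eta^2(\sigma|\alpha|^5+r).$$

*Proof.* *Step 1: two moment formulas.* Work on edge $j$. Let $m$ satisfy $\langle x\rangle^\delta m'\in L^1$, with limit $m_j$. Let $f$ be $v$ or $n(v)$; both are integrable by (2.4). With $G=G(x/\sqrt t)$, integration by parts gives
$$t^{-1/2}\int_jEmf=m_j\Big(G(0)f(o)+\int_jGf_x\Big)+\int_jm'\big(Gf-G(0)f(o)\big)+\int_jG(m-m_j)f_x .$$
Put $y=x/\sqrt t$ and $\Lambda=\|f\|_\infty+\|f_y\|_{L^2_y}$. We have $|Gf-G(0)f(o)|\lesssim\Lambda\min(1,\sqrt y)$, $|m-m_j|\lesssim\langle x\rangle^{-\delta}$, and
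$$\|\langle\sqrt t\,y\rangle^{-\delta}\langle y\rangle^{-1}\|_{L^2_y}\lesssim t^{-\delta/2}. \tag{4.5}$$
So the last two integrals are $O(\Lambda t^{-\delta/2})$.

In the resonant case, testing (1.1) against cutoffs of $\varphi$ gives $i\frac d{dt}\int u\varphi=\int b|u|^2u\varphi$. Taking $(m,f)=(\varphi^2,v)$ and $(m,f)=(\varphi^2\beta,n(v))$, we obtain
$$\alpha=a+\sum_jp_j\ell(\partial_yw_j)+O(\eta t^{-\theta}), \tag{4.6}$$
$$i\partial_\tau\alpha=\bar\beta\,n(a)+\sum_jp_j\beta_j\,\ell\big(\partial_yn(w_j)\big)+O(\eta^3t^{-\theta}). \tag{4.7}$$
In particular $|\alpha|\lesssim\eta$. Hence $r\lesssim\eta$ in both cases.

*Step 2: proof of (4.2).* The bound on $\rho$ follows from $Z=n(\alpha)S+R$. The $L^2$ component of the same identity reads
$$\partial_yw_j=(\varphi_j/\varphi)^2\sigma_jn(\alpha)\Psi+\varphi^{-1}\bar ER.$$
With (4.5), this gives the bound on $\partial_yw_j$.

If $\kappa=0$, then $|a-\alpha|\lesssim r$ follows from (4.6) and $\sum_jp_j\sigma_j=0$. If $\kappa>0$, it follows from (3.1).

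*Step 3: proof of (4.3).* We have $|w|^2\lesssim|a|^2+\min(\eta^2,\rho^2y)$. Therefore
$$\big\||w|^2\langle y\rangle^{-1}\big\|_2\lesssim|a|^2+\eta\rho\lesssim|\alpha|^2+\eta r. \tag{4.8}$$
Now insert (4.2) into $\partial_yn(w)=2|w|^2w_y+w^2\bar w_y$ and use (4.8).

*Step 4: proof of (4.4).* We may assume $\kappa=0$. In $\ell(2|w|^2w_y+w^2\bar w_y)$, first replace $w_y$ by $\sigma_jn(\alpha)\Psi$. By (4.2) and (4.8), the error is $O((|\alpha|^2+\eta r)r)$.

Next replace $w$ by $\alpha$. By (3.1) and (4.2),
$$|w-\alpha|\lesssim(\sigma|\alpha|^3+r)\langle y\rangle^{1/2}. \tag{4.9}$$
Since $|G\Psi|\lesssim\langle y\rangle^{-2}$, the error is $O(\eta\sigma|\alpha|^3(|\alpha|^3+r))$. Thus
$$\ell(\partial_yn(w_j))=\sigma_j|\alpha|^4\alpha\,\ell(2\Psi+\bar\Psi)+O(\mathfrak e).$$
Also $n(a)=n(\alpha)+O(\mathfrak e)$, and $\sum_jp_j\beta_j\sigma_j=\sigma^2$. Now (4.7) and Lemma 7 give (4.4). ∎

In particular, wherever $\alpha\ne0$,
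$$\partial_\tau|\alpha|=-\gamma|\alpha|^5+O(\mathfrak e). \tag{4.10}$$

## 5. The remainder is quintic

Define the envelope
$$Y(t)=\max_{T_0\le t'\le t}(t'/t)^{\theta/5}|\alpha(t')| .$$

**Proposition 9.** On $[T_0,T_*)$,
$$r\lesssim\sigma Y^5+\eta t^{-\theta},\qquad |\alpha|\le2\varepsilon,\qquad |a|+\rho\lesssim\varepsilon. \tag{5.1}$$

*Proof.* Let $T_0\le T\le t\le2T$ with $t<T_*$. Apply Corollary 5 in (3.2) and (3.3), with
$$(\psi,f)=(\beta',En(v)),\qquad((xq)',Ev),\qquad((\varphi^{-2})',E).$$
Its hypotheses hold by (3.1) and (4.1), with $m\lesssim\eta^3$, $\eta$ and $1$ respectively. The integrals $\int_j\psi$ equal $\beta_j-\beta(0_j)$, $0$ and $\varphi_j^{-2}-1$. We obtain
$$i\frac d{dt}\langle R,\mathbf U\rangle=t^{-1/2}\int E\beta\,\partial_xn(v)\,\bar P+t^{-1/2}\sum_jd_j\bar P(0_j)-i\,\partial_tn(\alpha)\,\langle S,\mathbf U\rangle+e(t).$$
Here $d_j=\beta_jn(a)+\frac i2a-\sigma_jn(\alpha)$, and $\int_T^t|e|\lesssim\eta T^{1/4-\theta}$. We estimate the first three terms.

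* The first is $O(t^{-3/4}\|\partial_yn(w)\|_2)$, which is controlled by (4.3).
* In the second, suppose $\kappa=0$. Then $\sum_jP(0_j)=0$, so $d_j$ may be replaced by $\sigma_j(n(a)-n(\alpha))=O(\eta^2r)$. If $\kappa>0$, then $d_j=O(|a|)=O(\eta t^{-1/4})$. In both cases, $\int_T^{2T}t^{-1/2}|P(0_j)|\,dt\lesssim T^{1/4}$ by (2.1).
* The third is $O(t^{-3/4}(\sigma|\alpha|^5+\eta^2r))$, by (4.4).

Integrate in time and take the supremum over test solutions. This gives
$$\|R(t)\|\le\|R(T)\|+CT^{1/4}\Big(\sup_{[T,t]}\big(\sigma|\alpha|^5+\eta^2r\big)+\eta T^{-\theta}\Big).$$
Let $r_*(t)=\sup_{T_0\le t'\le t}t'^{\,\theta}r(t')$. Sum the last inequality over the dyadic intervals starting at $T=2^kT_0\le t$. Since $t^\theta Y^5$ is nondecreasing, $\theta<1/4$, and $\|R(T_0)\|\le\eta T_0^{1/4-\theta}$, we get
$$r_*(t)\lesssim\sigma t^\theta Y(t)^5+\eta+\eta^2r_*(t).$$
Absorbing the last term proves the first bound in (5.1). It follows that
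$$\mathfrak e\lesssim\eta^2\sigma Y^5+\eta^3t^{-\theta}. \tag{5.2}$$

Suppose that $|\alpha|\le2\varepsilon$ up to some time. At earlier times where $|\alpha|\ge\varepsilon$, (4.10) and (5.2) give, for small $\eta$,
$$\partial_\tau|\alpha|\le-\gamma\varepsilon^5+C\eta^2\sigma\varepsilon^5+C\eta^3t^{-\theta}\le C\eta^3t^{-\theta}.$$
Hence $|\alpha|\le\varepsilon+C\eta^2\varepsilon\le\frac32\varepsilon$. By continuity, $|\alpha|\le2\varepsilon$ throughout. The last bound in (5.1) now follows from (4.2). ∎

## 6. The exterior region and the proof of Theorem 1

The bound $\|Z\|\lesssim\varepsilon t^{1/4}$ is critical. Used directly, it gives a non-integrable error in the asymptotic equation along a ray. We now gain regularity along each ray, once the ray has left the region $x\le2\sqrt t$.

Fix an edge $j$ and a velocity $c>0$. Put $t_c=\max(T_0,4/c^2)$. For $1\le s<T_*/t_c$ and $-1\le\xi\le4$, set
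$$t=t_cs,\qquad X=\sqrt{t_c}\,s,\qquad x=ct+X\xi,\qquad f(s,\xi)=(\varphi v)(t,x).$$
Then $x\ge X$ and $|f|\lesssim\eta$. Equation (1.1) becomes
$$if_s+s^{-2}f_{\xi\xi}=t_cV(x)f+s^{-1}b(x)\,n(f). \tag{6.1}$$
A change of variables gives the following bounds on $[-1,4]$, uniformly in $c$:
$$\int t_c|V|\,d\xi\lesssim s^{-2}X^{-\delta},\qquad |b-b_j|+\int|\partial_\xi b|\,d\xi\lesssim X^{-\delta}, \tag{6.2}$$
$$\|f_\xi\|_2\lesssim s^{1/4}\rho(t)+\eta X^{-\delta}\lesssim\varepsilon s^{1/4}. \tag{6.3}$$
Note also that $\eta^2X^{-\delta}=(\eta t_c^{-\theta})^2s^{-\delta}\le\varepsilon^2s^{-\delta}$.

**Lemma 10.** The oscillation $\omega(s)=\sup_{0\le\xi\le s^{-1/2}}|f(s,\xi)-f(s,0)|$ satisfies
$$\omega(s)\lesssim\min\big(\varepsilon s^{-\mu},\ \rho(t_cs)+\eta t_c^{-\theta}\big).$$

*Proof.* The second bound follows from (6.3) and Cauchy–Schwarz.

For the first, fix a real $\zeta\in C_c^\infty(-1,3)$ equal to $1$ on $[0,2]$. For $0<h\le1$ put
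$$\Delta_hf=f(s,\xi+h)-f(s,\xi),\qquad \mathcal E_h(s)=\int\zeta^2|\Delta_hf|^2d\xi .$$
If $s\le1/h$, then (6.3) gives $\mathcal E_h\lesssim\varepsilon^2h^2s^{1/2}\le\varepsilon^2h^{3/2}$.

For $s\ge1/h$, apply $\Delta_h$ to (6.1) and pair with $\zeta^2\Delta_hf$. This is legitimate because $f\in H^1$ and $f_s\in H^{-1}$, locally uniformly in $s$. Taking imaginary parts and using (6.2) and (6.3),
$$\begin{aligned}\mathcal E_h'&\lesssim s^{-2}h\|f_\xi\|_2^2+\eta^2s^{-2}X^{-\delta}+\eta^4s^{-1}hX^{-\delta}+\eta^2s^{-1}\mathcal E_h\\&\lesssim\varepsilon^2h\,s^{-1-\delta}+\eta^2s^{-1}\mathcal E_h .\end{aligned}$$
The four terms on the first line come from $\zeta'$, $V$, $\Delta_hb$ and $\Delta_hn(f)$, in that order. Apply Gronwall's inequality starting at $s=1/h$. For all $s$ and all $h\in(0,1]$, we get
$$\mathcal E_h(s)\lesssim\varepsilon^2s^{C\eta^2}h^{1+\delta}.$$

Let $f_h(\xi)$ be the average of $f$ over $[\xi,\xi+h]$. For $\xi\in[0,1]$, Cauchy–Schwarz gives
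$$|f_h(\xi)-f_{h/2}(\xi)|\lesssim h^{-1/2}\mathcal E_{h/2}^{1/2},\qquad |f_h(h)-f_h(0)|\le h^{-1/2}\mathcal E_h^{1/2}.$$
Telescoping yields $|f(s,h)-f(s,0)|\lesssim\varepsilon s^{C\eta^2}h^{\delta/2}$. Now take $h\le s^{-1/2}$, and take $\eta$ so small that $C\eta^2\le\delta/8$. ∎

**Proof of Theorem 1.** Fix $\psi\in C_c^\infty(0,1)$ with integral $1$. Put
$$\psi^s(\xi)=\sqrt s\,\psi(\sqrt s\,\xi),\qquad g(s)=\int\psi^sf\,d\xi.$$
Then $|g(s)-f(s,0)|\lesssim\omega(s)$. The functions $\partial_s\psi^s$ and $s^{-2}\partial_\xi^2\psi^s$ have mean zero and $L^1$ norm $O(1/s)$. So (6.1) and (6.2) give
$$is\,g'=b_j|g|^2g+O\big(\omega(s)+\eta t_c^{-\theta}s^{-\delta}\big)=b_j|g|^2g+O(\varepsilon s^{-\mu}). \tag{6.4}$$
Since $b_j$ is real, it follows that $|f(s,0)|\le|f(1,0)|+C\varepsilon$.

*Closing the bootstrap.* In the region $x\le2\sqrt t$, (3.1) and (5.1) give $|v|\lesssim\varepsilon$.

If $x>2\sqrt t$, take $c=x/t$, so that $t_c\le t$. The starting point $(t_c,ct_c)$ has either $t_c=T_0$ or $ct_c=2\sqrt{t_c}$. In both cases $|f(1,0)|\lesssim\varepsilon$, and hence $|v(t,x)|\lesssim\varepsilon$.

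Thus $\|v\|_\infty+\rho\le C_0\varepsilon$ on $[T_0,T_*)$, with $C_0\ge1$ independent of $M$. Fix $M=2C_0$. This improves (4.1), so by continuity we may take $T_*=\infty$. The decay estimate follows, using (2.4) for $0\le t\le T_0$ and complex conjugation for $t<0$.

*Asymptotics.* By (6.4), $|g|$ converges to a limit $g_\infty$ at rate $O(\varepsilon s^{-\mu})$. So $g\,e^{ib_jg_\infty^2\log t}$ has $s$-derivative $O(\varepsilon s^{-1-\mu})$. Call its limit $W_j(c)$. Then $|W_j(c)|=g_\infty\lesssim\varepsilon$, and
$$\big|f(s,0)-W_j(c)e^{-ib_j|W_j(c)|^2\log t}\big|\lesssim\varepsilon(t_c/t)^{\mu}.$$
This is (1.3) for $t\ge t_c$. If $1\le t<t_c$, then $t<T_0$ or $x^2<4t$, and (1.3) follows from the uniform bounds. The convergence is locally uniform in $c$. Hence $|W_j|$ is continuous, and then so is $W_j$.

Finally, the functions $c\mapsto(\varphi v)(t,ct)\,e^{ib_j|W_j(c)|^2\log t}$ converge to $W_j$ pointwise and boundedly. By (2.4) they are bounded in $L^2(c^2dc)$. So they converge in $L^2(dc)$, which says that $\|u-u_{\rm as}\|_2\to0$. ∎

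## 7. Proof of Theorem 2

By (4.9), uniformly for $x\le L\sqrt t$,
$$\sqrt t\,|u|/\varphi=|\alpha|+O_L(\sigma|\alpha|^3+r). \tag{7.1}$$
In the resonant case, $|\alpha'|\lesssim\|u\|_\infty\|u\|_2^2\lesssim\|u_0\|_\Sigma^3$. The time $T_0$ is now fixed, and $\eta$ is a fixed multiple of $\|u_0\|_\Sigma$. So, given any $C_1$, we can choose $C_*$ such that (1.4) implies
$$|\alpha(T_0)|>C_1\eta^3T_0^{-\theta}. \tag{7.2}$$

**Part 1.** Here $\alpha=0$ and $r\lesssim\eta t^{-\theta}$. Apply (7.1).

**Part 2.** Again $r\lesssim\eta t^{-\theta}$. By (4.4) and (5.2), $|\alpha|$ converges to a limit within $O(\eta^3T_0^{-\theta})$ of $|\alpha(T_0)|$. Apply (7.1) and (7.2).

**Part 3.** Let $C_1$ be large. Call a time $t_1\ge T_0$ *active* if
$$Y(t_1)=|\alpha(t_1)|>C_1\eta^3t_1^{-\theta}.$$
Under (1.4), the time $T_0$ is active.

*Suppose that no time is active.* Let $t'$ attain the maximum defining $Y(t)$. Then $Y(t')=|\alpha(t')|$, so $|\alpha(t')|\le C_1\eta^3t'^{-\theta}$. Hence $Y(t)\lesssim t^{-\theta/5}$. By (5.1) and (7.1), $u$ has fast local decay.

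*Suppose that $t_1$ is active.* Let $[t_1,t_2)$ be the maximal interval on which $Y<2|\alpha|$ and $|\alpha|>C_1\eta^3t^{-\theta}$. On this interval, (4.10) and (5.2) give
$$\big|\partial_\tau\log|\alpha|\big|\le C\eta^4+C/C_1\le\theta/10,$$
provided $C_1$ is large and $\eta$ is small. So $t^{\theta/10}|\alpha|$ is nondecreasing there. It follows that $Y=|\alpha|$ on the interval, and that both strict inequalities would persist at a finite $t_2$. Thus $t_2=\infty$.

From now on, constants may depend on the solution. We have $|\alpha|^5\gtrsim t^{-\theta/2}$, so $t^{-\theta}=o(|\alpha|^5)$. By (5.1), $r=O(|\alpha|^5)$.

By (4.10) and (5.2), $\partial_\tau|\alpha|\le-\frac\gamma2|\alpha|^5$ for large $t$. Hence $\alpha\to0$. The definition of $\mathfrak e$ then gives $\mathfrak e=o(|\alpha|^5)$. Therefore $\partial_\tau|\alpha|^{-4}\to4\gamma$, that is,
$$|\alpha(t)|\sim(4\gamma\log t)^{-1/4}.$$
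Together with (7.1), this proves (1.5).

Next, $2iZ=(x+2itD)u$, $\|S\|\asymp t^{1/4}$, and $\|R\|=O(t^{1/4}|\alpha|^5)$. So $\|Z\|\asymp t^{1/4}|\alpha|^3$, which is (1.7).

It remains to prove (1.6). For small $c$ we have $t_c=4/c^2$. By (1.7),
$$\sup_{t\ge t_c}\rho(t)+\eta t_c^{-\theta}\lesssim(\log t_c)^{-3/4}.$$
The geometric mean of the two bounds in Lemma 10 gives $\omega(s)\lesssim s^{-\mu/2}(\log t_c)^{-3/8}$. Integrating the first form of (6.4), we get
$$|W_j(c)|=|f(1,0)|+O\big((\log t_c)^{-3/8}\big).$$
By (1.5),
$$|f(1,0)|=\sqrt{t_c}\,|u(t_c,2\sqrt{t_c})|\sim\varphi_j(4\gamma\log t_c)^{-1/4}.$$
Since $\log t_c\sim2\log(1/c)$, this proves (1.6). ∎
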